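# Bishop–Gromov and Poincaré inequalities for graphs of non-negative Ollivier curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the volume doubling conjecture for triangle-free bounded-degree graphs of non-negative Ollivier–Ricci curvature, in the form of a Bishop–Gromov monotonicity theorem. We also prove a scale-invariant Poincaré inequality for all bounded-degree graphs of non-negative Ollivier–Ricci curvature, with or without triangles. In the triangle-free case these results give Gaussian heat kernel bounds, the parabolic Harnack inequality, the Cheng–Yau gradient estimate, and the diffusivity conjectured by Hutchcroft and Münch. Our proof of doubling uses that the edge weights are integers. We show that with bounded real weights, both doubling and diffusivity fail on a subgraph of $\mathbb Z^2$.

## 1. Introduction

### Background

Ollivier [15, 16] asked whether non-negative curvature rules out expanders (Problem T), and whether it implies a Bishop–Gromov theorem (Problem L). Salez [17] answered the first question, and Münch and Salez [14] made the answer quantitative. Kamtue, Liu, Münch and Peyerimhoff [10] extended it to entropic curvature.

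On manifolds, non-expansion is a weak consequence of the Bishop–Gromov and Li–Yau theory, which rests on volume doubling and the Poincaré inequality. For bounded-degree graphs of non-negative Bakry–Émery curvature, these two properties were proved by Guo, Huang and Huang [7], following Blachar, Pajot and Salez [3].

For Ollivier curvature, the best known result is polynomial growth. After work of Hutchcroft and Münch [9] and Zhou [18], it was proved by Bai, Cheng and Hua [1] and by Ding, Liu and Zhou [6]. Another proof was announced by Brena, Hutchcroft and Münch (see [6]). With the Varopoulos–Carne bound, polynomial growth gives a displacement bound $O(\sqrt{t\log t})$ for the random walk. The following questions remained open:

* volume doubling, stated as a conjecture in [1];
* the Poincaré inequality and the Cheng–Yau estimate, listed as open in [2];
* diffusivity from every starting point [9, Conjecture 5.1].

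### Setting

A *network* is a connected simple graph $(V,E)$, finite or infinite, with $|V|\ge2$, together with symmetric conductances $c(x,y)>0$ on edges and vertex weights $m(x)\ge 2\sum_y c(x,y)$. We put $c=0$ on non-edges. Its lazy random walk $(X_t)$ has kernel $P(x,y)=c(x,y)/m(x)$ for $y\ne x$, and $\Delta=P-I$.

We write $d$ for the graph distance, $B(o,r)$ and $S(o,r)$ for closed balls and spheres, and
$$|\nabla u|(x)=\max_{y\sim x}|u(y)-u(x)|.$$

Let $D\ge4$ be an integer. The network is *$D$-bounded* if $c\ge1$ on edges and $m\le D$. Lazy simple random walk on a graph with degrees at most $D/2$ is the case $c=1$, $m=2\deg$.

The network has *non-negative curvature* if, for every edge $xy$, there is a coupling $(X,Y)$ of $P(x,\cdot)$ and $P(y,\cdot)$ with $\mathbb E\,d(X,Y)\le1$. For simple random walk this is equivalent to non-negative Lin–Lu–Yau curvature [4]. It implies that $P$ preserves the class of $1$-Lipschitz functions.

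We also use the condition that every edge $xy$ admits a coupling with
$$\mathbb E\,d(X,Y)+\mathbb P\big(X=Y\notin\{x,y\}\big)\le1. \tag{$*$}$$
On a triangle-free graph the second term vanishes, so **for triangle-free graphs, $(*)$ is exactly non-negative curvature**. Condition $(*)$ also holds on any graph with non-negative Ollivier sectional curvature, meaning that $d(X,Y)\le1$ can be achieved almost surely.

### Results

**Theorem 1 (Bishop–Gromov).** There is an integer $N=O(D^4\log D)$ such that, in every $D$-bounded network with integer conductances satisfying $(*)$,
$$|S(o,r)|\le \frac Nr\,|B(o,r-1)|\qquad\text{for all } o\in V \text{ and integers } r\ge1 .$$
Equivalently, $|B(o,r)|\big/\binom{r+N}{N}$ is non-increasing in $r$. In particular, $|B(o,2r)|\le 2^N|B(o,r)|$.

The model space is the orthant $\mathbb Z_{\ge0}^N$ seen from its corner. The theorem applies to simple random walk on every triangle-free graph of bounded degree and non-negative curvature.

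**Theorem 2 (Poincaré inequality).** Consider any network of non-negative curvature with $P(x,y)\ge1/D$ on edges. For all $o\in V$, integers $r\ge1$, functions $u:V\to\mathbb R$ and $p\in\{1,2\}$,
$$\min_{\lambda\in\mathbb R}\sum_{B(o,r)}|u-\lambda|^p\,m\le 2\,(50Dr)^p\sum_{B(o,7Dr)}|\nabla u|^p\,m .$$

This theorem allows triangles and real weights, and it does not assume doubling.

**Theorem 3 (Li–Yau theory).** Consider a $D$-bounded network of non-negative curvature that is volume doubling. The following hold, with $C$ depending only on $D$ and the doubling constant.

1. The parabolic Harnack inequality holds. For $t\ge\max\{1,d(x,y)\}$,
$$\frac{e^{-Cd(x,y)^2/t}}{C\,|B(x,\sqrt t)|}\le P^t(x,y)\le\frac{C\,e^{-d(x,y)^2/(Ct)}}{|B(x,\sqrt t)|}.$$
2. $\mathbb E_x\,d(x,X_t)^2\le Ct$ for all $x$ and $t$.
3. If $u>0$ is harmonic on $B(x,r)$, with $r\ge1$, then $|\nabla u|(x)\le C\,u(x)/r$.
4. If $V$ is finite, the spectral gap lies between $C^{-1}\operatorname{diam}^{-2}$ and $C\operatorname{diam}^{-2}$.

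In particular, under the hypotheses of Theorem 1, all four hold with $C=C(D)$.

Part 4 gives the exact order of the spectral gap, and so is the sharp form of non-expansion for these graphs.

**Theorem 4 (Failure for real weights).** For some $D$ there is a $D$-bounded network of non-negative curvature on an induced subgraph of $\mathbb Z^2$, with a vertex $o$, a constant $\gamma>0$ and sequences $R_j,t_j\to\infty$, such that
$$|B(o,2R_j)|\ge R_j^{\gamma}\,|B(o,R_j)|,\qquad \mathbb E_o\,d(o,X_{t_j})\ge\gamma\sqrt{t_j\log t_j}.$$

Polynomial growth does hold for real weights [6]. Theorem 4 therefore shows that the bound $\sqrt{t\log t}$ is optimal in that generality. It also shows that doubling cannot be deduced from curvature, reversibility and bounded weights alone.

**What remains open.** We do not prove doubling for unweighted graphs that contain triangles and violate $(*)$. For those graphs, Theorem 2 settles the Poincaré inequality, and Theorem 3 reduces the other questions to doubling.

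**Ideas from earlier work.** Splitting a set according to the first step of a geodesic, with a potential that drops at each split, is the mechanism behind polynomial growth in [1, 6]. The new ingredients of Theorem 1 are a Laplacian comparison internal to convex sets and a flux argument that charges the length of geodesics to volume. The fixed point in Section 3 is an obstacle version of the extremal Lipschitz extension method of Hua and Münch [8] and Münch [13]. The coupling in Section 4 follows [12, 17, 2].

## 2. Proof of Theorem 1

Fix $o$ and $r\ge1$, and put $h=d(o,\cdot)$. Write $x\preceq y$ if $h(y)-h(x)=d(x,y)$. This is a partial order. If $x\preceq y$, every geodesic from $x$ to $y$ is a chain along which $h$ increases by one at each step.

Call $U\subseteq V$ *convex* if $x\preceq y\preceq z$ and $x,z\in U$ imply $y\in U$. For $x\in U$ define
$$\psi_U(x)=\sum_{y\in U}c(x,y)\,\big(h(y)-h(x)\big).$$
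This is an integer, and $|\psi_U(x)|\le m(x)/2\le D/2$.

**Lemma 2.1 (Comparison inside convex sets).** If $U$ is convex and $x\preceq y$ are in $U$, then
$$\frac{\psi_U(y)}{m(y)}\le\frac{\psi_U(x)}{m(x)}.$$

*Proof.* A geodesic from $x$ to $y$ stays in $U$, so we may assume $x\sim y$ and $h(y)=h(x)+1$. Take a coupling $(X,Y)$ as in $(*)$. Let $\tilde X=X$ if $X\in U$, and $\tilde X=x$ otherwise. Define $\tilde Y$ likewise, using $y$. We claim that
$$h(\tilde Y)-h(\tilde X)\le d(X,Y)+\mathbf 1\{X=Y\notin\{x,y\}\}. \tag{1}$$

* If $X,Y\in U$, this holds because $h$ is $1$-Lipschitz.
* If $X,Y\notin U$, the left side is $1$ and the right side is at least $1$.
* Suppose that $X\notin U$, $Y\in U$ and (1) fails. Then
$$h(Y)-h(x)\ge 1+d(X,Y)=d(x,X)+d(X,Y).$$
This forces $x\preceq X\preceq Y$, contradicting convexity.
* Similarly, if $X\in U$, $Y\notin U$ and (1) fails, then $X\preceq Y\preceq y$, again a contradiction.

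Taking expectations in (1) gives $1+\psi_U(y)/m(y)-\psi_U(x)/m(x)\le1$. ∎

Call $U\subseteq B(o,r)$ *rooted at $w$* if it is convex, contains $w$, and $w\preceq x$ for all $x\in U$. Write $U_s=U\cap\{h=s\}$ and $U_{<s}=U\cap\{h<s\}$.

Let $F_s(U)$ be the total conductance of the edges between $U_{s-1}$ and $U_s$. When $\psi_U$ is summed over $U_{<s}$, the edges inside $U_{<s}$ cancel. Hence
$$F_s(U)=\sum_{x\in U_{<s}}\psi_U(x). \tag{2}$$
Every vertex of $U$ other than $w$ has a neighbour in $U$ one level lower. Therefore
$$|U_s|\le F_s(U)\le \tfrac D2\min\{|U_{s-1}|,|U_s|\}\qquad(s>h(w)). \tag{3}$$

Let ${\downarrow}U=\{x: x\preceq u\text{ for some }u\in U\}$, which is convex. Define the *rank* of $U$ by
$$k(U)=\left\lfloor D\left(\frac{\psi_{\downarrow U}(w)}{m(w)}+\frac12\right)\right\rfloor\in\{0,\dots,D\}.$$

**Lemma 2.2 (Splitting).** Let $U$ be rooted at $w$, and let $w'\in U$ be a neighbour of $w$. Put $U'=\{x\in U:x\succeq w'\}$ and $U''=U\setminus U'$. Then $U'$ is rooted at $w'$, $U''$ is rooted at $w$, and
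$$k(U')\le k(U),\qquad k(U'')\le k(U)-1 .$$

*Proof.* The first two assertions follow from the definitions.

Let $A\subseteq A'$ be downward closed sets and let $x\in A$. All lower neighbours of $x$ lie in $A$. So $\psi_{A'}(x)-\psi_A(x)$ is the total conductance from $x$ to its upper neighbours in $A'\setminus A$. This observation and Lemma 2.1 give
$$\frac{\psi_{\downarrow U'}(w')}{m(w')}\le\frac{\psi_{\downarrow U}(w')}{m(w')}\le\frac{\psi_{\downarrow U}(w)}{m(w)},$$
so $k(U')\le k(U)$.

Since $w'\notin{\downarrow}U''$, the same observation gives $\psi_{\downarrow U''}(w)\le\psi_{\downarrow U}(w)-1$. As $m(w)\le D$, we get $k(U'')\le k(U)-1$. ∎

In particular, a rooted set of rank $0$ is a single vertex. By Pascal's rule and induction on $\ell+k$, a set $U$ rooted at $w$ with rank at most $k$ satisfies
$$\big|\{x\in U:h(x)\le h(w)+\ell\}\big|\le\binom{\ell+k}{k}\le(\ell+1)^k. \tag{4}$$

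Fix an integer $L=O(D^2\log D)$ with $(1+2/D)^L>\frac D2(L+1)^D$. The next lemma is the only place where integrality of the conductances is used.

**Lemma 2.3.** If $U$ is rooted at $w$, there is $v\in U$ with $h(v)\le h(w)+L$ and $\psi_U(v)\le0$. If $|U|\ge2$, then $v\ne w$.

*Proof.* Suppose there is no such $v$. Then $\psi_U\ge1$ on all levels up to $h(w)+L$. By (2) and (3), $F_{h(w)+1}(U)\ge1$ and
$$F_{s+1}(U)\ge F_s(U)+|U_s|\ge(1+2/D)\,F_s(U)\qquad\text{for } h(w)<s\le h(w)+L .$$
Thus $(1+2/D)^L\le F_{h(w)+L+1}(U)\le\frac D2(L+1)^D$ by (3) and (4). This contradicts the choice of $L$.

Finally, if $|U|\ge2$ then $\psi_U(w)>0$, so $v\ne w$. ∎

**Proposition 2.4.** If $U\subseteq B(o,r)$ is rooted at $w$, then
$$(r-h(w))\,|U_r|\le k(U)\,\frac{DL}2\,|U_{<r}| .$$

*Proof.* We use induction on $k(U)$. The left side vanishes when $U$ is a single vertex, so assume $|U|\ge2$. Then $k(U)\ge1$.

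We construct an upward path $w=w_0,w_1,\dots,w_n$ in $U$, with marked indices $0=j_0<j_1<\dots<j_q=n$. Write $U^j=\{x\in U:x\succeq w_j\}$. Suppose the path has reached $w_{j_i}$. If $U^{j_i}$ is a single vertex, stop. Otherwise apply Lemma 2.3 to $U^{j_i}$, and extend the path along a geodesic to the resulting vertex, which becomes $w_{j_{i+1}}$. Then $1\le j_{i+1}-j_i\le L$, and the construction terminates because $U$ is finite.

By Lemma 2.1, $\psi_{U^{j_i}}\le0$ on all of $U^{j_{i+1}}$. For $i<q$ we have $h(w_{j_i})<r$, so (3) and (2) give
$$|U^{j_i}_r|\le F_r(U^{j_i})\le\frac D2\,\big|(U^{j_i}\setminus U^{j_{i+1}})_{<r}\big| .$$
The sets on the right are disjoint, and the sets $U^j$ decrease with $j$. Therefore
$$\sum_{j=1}^n|U^j_r|\le L\sum_{i<q}|U^{j_i}_r|\le\frac{DL}2\,|U_{<r}| . \tag{5}$$

Now partition $U$ into $J^j=U^j\setminus U^{j+1}$ for $j<n$, and $J^n=\{w_n\}$. By Lemma 2.2, each $J^j$ with $j<n$ is rooted at $w_j$ and has rank at most $k(U)-1$. Since $h(w_j)=h(w)+j$,
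$$(r-h(w))\,|U_r|=\sum_{j=0}^n(r-h(w_j))\,|J^j_r|+\sum_{j=0}^n j\,|J^j_r| .$$
In the first sum the term $j=n$ vanishes. By induction, the other terms total at most $(k(U)-1)\frac{DL}2|U_{<r}|$. The second sum equals $\sum_{j=1}^n|U^j_r|$, which is bounded by (5). Adding the two bounds proves the proposition. ∎

Taking $U=B(o,r)$ gives $r\,|S(o,r)|\le N\,|B(o,r-1)|$ with $N=D^2L$. The other statements of Theorem 1 follow from
$$\binom{r+N}{N}=\Big(1+\frac Nr\Big)\binom{r-1+N}{N},\qquad\binom{2r+N}{N}\le2^N\binom{r+N}{N}.\qquad∎$$

## 3. Proof of Theorem 2

Fix $o$ and $r$. Call $W\subseteq V$ *thin* if every $v\ge0$ that vanishes outside $W$ satisfies
$$\sum_{B(o,r)}v^p\,m\le(50Dr)^p\sum_{B(o,7Dr)}|\nabla v|^p\,m\qquad(p=1,2).$$
The empty set is thin.

**Proposition 3.1.** In every partition $V=V_+\sqcup V_-$, at least one part is thin.

This implies Theorem 2 as follows. Only the values of $u$ on a finite ball matter, so we may assume that $u$ takes finitely many values. Let $\lambda$ be the smallest value of $u$ for which $\{u>\lambda\}$ is thin. Then either $\{u<\lambda\}$ is empty or its complement is not thin. In both cases $\{u<\lambda\}$ is thin. Adding the inequalities for $(u-\lambda)_+$ and $(\lambda-u)_+$ gives the theorem.

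*Proof of Proposition 3.1.* We may assume both parts are non-empty. Let $Z$ be the set of endpoints of edges between the two parts, and put $T=3r$.

**Step 1: an obstacle problem on $Z$.** Given $\varphi:Z\to[-T,T]$ that is $1$-Lipschitz for $d$, define
$$E\varphi(x)=\begin{cases}\min_{z\in Z}\big(\varphi(z)+d(z,x)\big),&x\in V_+,\\[2pt] \max_{z\in Z}\big(\varphi(z)-d(z,x)\big),&x\in V_-.\end{cases}$$
Each formula defines a $1$-Lipschitz function that agrees with $\varphi$ on $Z$. So $E\varphi$ changes by at most $1$ across every edge, and is $1$-Lipschitz.

Let $\Theta\varphi$ be the restriction of $P(E\varphi)$ to $Z$, truncated to $[-T,T]$. By non-negative curvature, $\Theta\varphi$ is again $1$-Lipschitz. The map $\Theta$ preserves order. It is also continuous under pointwise convergence, because $E\varphi(x)$ depends only on the finitely many $z$ with $d(z,x)\le d(Z,x)+2T$. Hence the iterates of $\Theta$, started from the constant $-T$, increase to a fixed point $\varphi$.

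Put $f=E\varphi$. For $z\in Z$, the fixed point equation gives
$$f(z)<T\ \Rightarrow\ \Delta f(z)\le0,\qquad f(z)>-T\ \Rightarrow\ \Delta f(z)\ge0 .$$
These properties are unchanged if we exchange $V_+$ with $V_-$ and replace $f$ by $-f$. So we may assume $f(o)\le0$. We show that $V_+$ is then thin.

The function $f$ has the following properties:

(a) $f\ge-T$ on $V_+\cup Z$.

(b) $\Delta f\le0$ on $V_+\cap\{f<T\}$.

(c) Every $x\in V_+\setminus Z$ has a neighbour $x^-$ with $f(x^-)=f(x)-1$.

Property (a) is clear. For $x\in V_+$, choose $z\in Z$ with $f(x)=f(z)+d(z,x)$. A geodesic from $x$ to $z$ gives (c). Since $Pf$ is $1$-Lipschitz,
$$\Delta f(x)-\Delta f(z)=Pf(x)-Pf(z)-d(z,x)\le0 .$$
As $f(z)\le f(x)$, this gives (b).

**Step 2: a cutoff adapted to $f$.** Define
$$\xi=T-f-\frac{d(o,\cdot)}D,\qquad \chi=\xi_+^2,\qquad a=\big(\xi+\tfrac12\big)_+^2-\xi_+^2\ \ge\ \xi_+ .$$
On $B(o,r)$ we have $f\le r$, and so $a\ge r$. By (a), on $V_+\cup Z$ we have
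$$\chi\le6r\,a,\qquad a\le7r,\qquad a=0\text{ outside }B(o,7Dr). \tag{6}$$

For $x\in V_+$ consider
$$I(x)=\sum_yc(x,y)\,\big(\chi(x)-\chi(y)\big)\big(f(y)-f(x)\big).$$
If $|f(y)-f(x)|\ge1/D$, then $\xi(x)-\xi(y)$ is zero or has the sign of $f(y)-f(x)$, so the corresponding term is non-negative. Otherwise $|\xi(x)-\xi(y)|\le2/D\le\frac12$, and convexity of $s\mapsto s_+^2$ gives $|\chi(x)-\chi(y)|\le a(x)$. So the negative terms total at least $-m(x)a(x)/(2D)$.

If $x\notin Z$, then $\xi(x^-)\ge\xi(x)+\frac12$, and the term $y=x^-$ is at least $m(x)a(x)/D$. Therefore
$$I(x)\ge\frac{m(x)a(x)}{2D}\,\big(1-2\cdot\mathbf 1_Z(x)\big). \tag{7}$$

**Step 3: summation by parts.** Let $g\ge0$ vanish outside $V_+$. Then $g\chi$ has finite support, contained in $V_+\cap\{f<T\}$. By (b),
$$0\le-\sum_xg\chi\,\Delta f\,m=\sum_{xy\in E}c(x,y)\big(g\chi(y)-g\chi(x)\big)\big(f(y)-f(x)\big).$$
Insert the identity
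$$g\chi(y)-g\chi(x)=\tfrac{g(x)+g(y)}2\big(\chi(y)-\chi(x)\big)+\tfrac{\chi(x)+\chi(y)}2\big(g(y)-g(x)\big).$$
Using $|f(y)-f(x)|\le1$ and $\sum_yc(x,y)\le m(x)/2$, we obtain
$$\tfrac12\sum gI\le\tfrac14\sum\chi\,|\nabla g|\,m .$$

We have $g\le|\nabla g|$ on $Z$, and $|\nabla g|=0$ outside $V_+\cup Z$. So (7) and (6) give
$$\sum g\,a\,m\le\sum(D\chi+2a)\,|\nabla g|\,m\le K\sum|\nabla g|\,a\,m,\qquad K=7Dr. \tag{8}$$

Now let $v\ge0$ vanish outside $V_+$. For $p=1$, take $g=v$ in (8).

For $p=2$, take $g=v^2$ and use
$$K|\nabla v^2|\le2Kv|\nabla v|+K|\nabla v|^2\le\tfrac12v^2+3K^2|\nabla v|^2 .$$
This gives $\sum v^2\,a\,m\le6K^2\sum|\nabla v|^2\,a\,m$.

Finally, remove the weight $a$ using (6) and the bound $a\ge r$ on $B(o,r)$. The resulting constants are $7K\le50Dr$ and $42K^2\le(50Dr)^2$. Thus $V_+$ is thin. ∎

## 4. Proof of Theorem 3

In this section, constants depend only on $D$ and the doubling constant.

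**Part 1.** Delmotte's theorem [5] applies to reversible kernels with $P(x,x)$ and $P(x,y)$, $x\sim y$, bounded below. It states that the parabolic Harnack inequality and the two-sided Gaussian bounds are each equivalent to volume doubling together with
$$\min_\lambda\sum_{B(o,r)}(u-\lambda)^2m\le Cr^2\sum_{x,y\in B(o,2r)}c(x,y)\big(u(x)-u(y)\big)^2. \tag{9}$$
For finite $V$, apply it to the independent product with lazy walk on $\mathbb Z$, which inherits both hypotheses.

Inequality (9) follows from Theorem 2 by the usual covering argument. It is immediate for $r<30D$, since the ball is then connected and of bounded size. Otherwise put $\rho=\lfloor r/(30D)\rfloor$ and take a maximal set of points $x_i\in B(o,r)$ at mutual distances greater than $\rho$. By doubling, there are boundedly many of them, and each $B(x_i,\rho)$ has measure comparable to that of $B(o,r)$.

Join $x_i$ to $x_j$ when $d(x_i,x_j)\le2\rho+1$. This gives a connected graph. Apply Theorem 2 to each ball $B(x_i,4\rho)$, with minimiser $\lambda_i$. Only edges inside $B(o,2r)$ are involved. If $x_i$ and $x_j$ are joined, both of their balls contain $B(x_j,\rho)$. Hence $m(B(o,r))(\lambda_i-\lambda_j)^2$ is bounded by the right side of (9). Chaining these bounds proves (9).

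**Part 2.** Sum the Gaussian upper bound over dyadic annuli and use doubling.

**Part 3.** For $r<12$, use $u(y)\le Du(x)$ for $y\sim x$. So assume $R=\lfloor r/4\rfloor\ge3$.

We work with $\hat P=(I+P)/2$, which has the same harmonic functions and also satisfies Part 2. Chebyshev's inequality and the strong Markov property at the exit time from $B(z,\rho)$ give, for this walk,
$$\mathbb P_z\Big(\max_{s\le t}d(z,X_s)>\rho\Big)\le Ct/\rho^2. \tag{10}$$

Couple two $\hat P$-walks as follows. From a position $(z,z')$ with $z\ne z'$, take a coupling $(X,Y)$ of $P(z,\cdot)$ and $P(z',\cdot)$ with $\mathbb E\,d(X,Y)\le d(z,z')$. Let $z''$ be a neighbour of $z'$ that is closer to $z$.

* With probability $\frac12$, move to $(X,Y)$, except that the second walker stays put if $Y=z''$.
* With probability $\frac12P(z',z'')$, move to $(z,z'')$.
* Otherwise stay.

After the meeting time $\tau$, the walkers move together. Their distance is a non-negative supermartingale with increments bounded by $2$. Before $\tau$, its increment equals $-1$ with probability at least $1/(2D)$ and equals $0$ with probability at least $\frac14$. Its conditional variance is therefore bounded below. Starting from $x\sim y$, the standard hitting estimate for such supermartingales [11, Proposition 17.20] gives
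$$\mathbb P(\tau>t)\le C/\sqrt{t+1}.$$

Let $\sigma$ be the first time a walker leaves $B(x,R)$. Choose $J$ with $2^{J-1}<R\le2^J$, and put
$$t_j=4^j-1,\qquad \rho_j=\tfrac R{10}\,2^{-(J-j)/4}.$$
Then $1+\sum_{j<J}\rho_j\le R$. If $\sigma<\tau\le t_J$, there is a $j<J$ such that $\tau>t_j$ and, during $[t_j,t_{j+1}]$, some walker moves farther than $\rho_j$ from its position at time $t_j$. By the Markov property and (10),
$$\mathbb P(\sigma<\tau)\le\frac CR+C\sum_{j<J}2^{-j}\,\frac{4^j}{\rho_j^2}\le\frac {C'}R .$$
Optional stopping at $\sigma\wedge\tau$ now gives $|u(x)-u(y)|\le\frac{C'}R\max_{B(x,R+1)}u$. By the Harnack inequality, this maximum is at most $Cu(x)$.

**Part 4.** The lower bound is Theorem 2 with $r=\operatorname{diam}$. For the upper bound, take $x,y$ at distance $\operatorname{diam}$. By doubling, the balls of radius $\operatorname{diam}/3$ around $x$ and $y$ each carry a fixed fraction of the total mass. So, under the stationary distribution, $d(x,\cdot)$ has variance at least $\operatorname{diam}^2/C$ and Dirichlet energy at most $1$. ∎

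## 5. Proof of Theorem 4

We build a slowly widening strip on which the distance from $o$ has a small positive drift that is constant over long stretches. In this section, implied constants are absolute.

### The graph

View $\mathbb Z^2$ as $\{(s,k):s+k\text{ even}\}$, with upward steps $(1,\pm1)$. We call $s$ the level and $k$ the column. We will choose widths $n_0=1$ and $n_s\in\{n_{s-1},n_{s-1}+1\}$, with an increase allowed only when $s+n_{s-1}$ is even. Take the subgraph induced on
$$V=\{(s,k):\ s\ge0,\ 0\le k\le n_s,\ s+k\text{ even}\},\qquad o=(0,0).$$

By parity, the vertices on a level $s\ge1$ satisfy $k\le n_{s-1}$. This has three consequences.

* The edges between levels $s$ and $s+1$ are indexed by $1\le k\le n_s$, where the $k$-th edge joins columns $k-1$ and $k$. We denote its conductance by $c_{s,k}$.
* Every vertex other than $o$ has a lower neighbour, so $d(o,(s,k))=s$.
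* If a vertex has two upper neighbours, or two lower neighbours, then the fourth vertex of the square they span lies in $V$.

### A criterion for non-negative curvature

Write $\omega(x,y)=c(x,y)/m(x)$, with $\omega=0$ for missing edges. Suppose that the following two conditions hold.

**(A)** The drift $\sum_y\omega(x,y)\,(s(y)-s(x))$ is a non-increasing function of the level $s(x)$.

**(B)** For every edge from $x$ to $y=x+e$, where $e$ is one upward step and $e'$ is the other,
$$\omega(x,x+e')\le\omega(y,y+e'),\qquad \omega(y,y-e')\le\omega(x,x-e').$$

Both conditions are preserved when $c$ or $m$ is multiplied by a constant. If $c$ and $m$ are bounded above and away from zero, such a rescaling produces a $D$-bounded network for some $D$.

This network has non-negative curvature. For the edge from $x$ to $y=x+e$, let the walkers take the step $e'$ together as often as possible, and likewise the step $-e'$. Let all other jumps occur one at a time, which is possible by laziness. By (B), every outcome satisfies $d(X,Y)=s(Y)-s(X)$. By (A), the expectation of this quantity is at most $1$.

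### Profiles

A *profile of width $n$* is a list $(p_0,\dots,p_n;q_1,\dots,q_n)$ of positive numbers. The $p_k$ will be vertex weights, and the $q_k$ will approximate conductances. We need
$$\frac{p_1}{p_0}>\frac{q_2}{q_1}>\frac{p_2}{p_1}>\dots>\frac{q_n}{q_{n-1}}>\frac{p_n}{p_{n-1}},\quad\text{with consecutive logarithms differing by}\gtrsim n^{-3}. \tag{11}$$

Let $\phi(t)=e^{-1/(t+1)}$, $\bar p_k=\phi(k)$, $\bar q_k=\phi(k-\frac12)$ and $A_n=\bar q_1+\dots+\bar q_n$. The profile $(\bar p;\bar q)$ satisfies (11), because the logarithms of its ratios are $\frac1{(t+1)(t+2)}$ for $t=0,\frac12,\dots,n-1$.

For $n\ge2$ and $1\ge\lambda\ge\mu\ge\frac12$, modify four entries of $(\bar p;\bar q)$:
$$q_{n-1}=\lambda\bar q_{n-1},\qquad q_n=\lambda\mu\,\bar q_n,\qquad p_{n-1}=\mu\,\bar p_{n-1},\qquad p_n=\tfrac\mu2\,\bar p_n .$$
This multiplies the last four ratios in (11) by $\lambda,\mu,\mu,\frac12$, the first of them being absent when $n=2$. So (11) still holds. All entries lie in $[\frac1{4e},1]$.

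Let $(\lambda,\mu)$ move linearly from $(\lambda_n,\frac12)$ to $(1,1)$, where
$$\lambda_n=\frac{\bar q_{n-1}}{\bar q_{n-1}+\bar q_n/2}\in\big[\tfrac12,\tfrac23\big].$$
The total $F=\sum_k q_k$ then increases from $A_{n-1}$ to $A_n$, at a speed bounded below. Let $\Pi(n,F)$ be the profile with total $F$, and set $\Pi(n,F)=\Pi(n,A_n)$ for $F>A_n$. For $n=1$ and $F\ge A_1$, put $\Pi(1,F)=(\bar p_0,\bar p_1/2;\bar q_1)$.

These profiles have two further properties:

* The entries of $\Pi(n,F)$, and the partial sums of its $q$-entries, are Lipschitz in $F$, uniformly in $n$.
* The profiles $\Pi(n,A_n)$ and $\Pi(n+1,A_n)$ have the same entries $p_0,\dots,p_n$ and $q_1,\dots,q_{n-1}$.

### The weights

Let $N_j=2^{2^j}$ for $j\ge0$, and let $\varepsilon>0$ be a small constant. Start with $n_0=1$, $F_0=A_1$ and $m(o)=\bar p_0$. Write $(p^s;q^s)=\Pi(n_s,F_s)$. For $s\ge1$ define, in this order:

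* $m(s,k)=p^{s-1}_k$ for the vertices on level $s$;
* $\beta_s=\varepsilon N_j^{-4}$, where $j$ is the least index with $N_j>n_{s-1}$;
* $F_s=F_{s-1}+\beta_s\sum_km(s,k)$;
* $n_s=n_{s-1}+1$ if $F_{s-1}\ge A_{n_{s-1}}$ and $s+n_{s-1}$ is even, and $n_s=n_{s-1}$ otherwise.

Sums of $m(s,\cdot)$ run over the vertices on level $s$. The widths tend to infinity.

Put $\eta=\varepsilon n_s^{-3}$ and $Q^s(k)=q^s_1+\dots+q^s_k$. Each increment of $F$ is $O(\eta)$, and the width increases within two steps after $F$ reaches $A_n$. So, for small $\varepsilon$,
$$A_{n_s-1}\le F_s\le A_{n_s}+O(\eta),$$
where $A_0=0$. The two properties of the profiles now give
$$\begin{aligned}
&p^s_k=p^{s-1}_k+O(\eta)&&(k\le n_{s-1}),\\
&q^s_k=q^{s-1}_k+O(\eta),\quad Q^s(k)=Q^{s-1}(k)+O(\eta)&&(k<n_{s-1}),\\
&Q^s(n_s)=F_s+O(\eta).
\end{aligned} \tag{12}$$

We define the conductances through their partial sums: $c_{s,k}=C_s(k)-C_s(k-1)$. Put $C_s(k)=0$ for $k\le0$ and $C_s(k)=F_s$ for $k\ge n_s$. For $0<k<n_s$ with $s+k$ even, put $C_s(k)=Q^s(k)$. For $0<k<n_s$ with $s+k$ odd, put
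$$C_s(k)=C_{s-1}(k)+\beta_s\sum_{i<k}m(s,i). \tag{13}$$
In this last case, parity forces $k<n_{s-1}$, so that $C_{s-1}(k)=Q^{s-1}(k)$. By (12),
$$c_{s,k}=q^s_k+O(\eta)\qquad(1\le k\le n_s). \tag{14}$$
For small $\varepsilon$, all weights are therefore bounded above and away from zero.

**Verification of (A).** For $s\ge1$, identity (13) holds for every integer $k$ with $s+k$ odd. Indeed, it is trivial for $k\le0$, and it is the definition of $F_s$ for $k\ge n_s$. At a vertex $(s,k)$ with $s\geq 1$, the upward conductance minus the downward conductance is thus
$$\big[C_s(k+1)-C_s(k-1)\big]-\big[C_{s-1}(k+1)-C_{s-1}(k-1)\big]=\beta_s\,m(s,k).$$
So the drift on level $s\ge1$ is exactly $\beta_s$, which is non-increasing. At $o$ the drift is $\bar q_1/\bar p_0>1>\beta_1$.

**Verification of (B).** An inequality in (B) with non-zero left side concerns a square contained in $V$. For the square with bottom vertex $(s,k)$, where $1\le k<n_s$, the four inequalities are
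$$\frac{c_{s,k+1}}{m(s,k)}\le\frac{c_{s+1,k}}{m(s+1,k-1)},\qquad\frac{c_{s+1,k+1}}{m(s+2,k)}\le\frac{c_{s,k}}{m(s+1,k-1)},$$
$$\frac{c_{s,k}}{m(s,k)}\le\frac{c_{s+1,k+1}}{m(s+1,k+1)},\qquad\frac{c_{s+1,k}}{m(s+2,k)}\le\frac{c_{s,k+1}}{m(s+1,k+1)}.$$

Each inequality contains exactly one conductance $c_{s',k+1}$, with $s'\in\{s,s+1\}$. By (12) and (14), all four quantities in that inequality are within $O(\eta)$ of the corresponding entries of the profile $(p^{s'};q^{s'})$.

For that profile, the inequalities in the first row read $q_{k+1}/p_k\le q_k/p_{k-1}$, and those in the second row read $q_k/p_k\le q_{k+1}/p_{k+1}$. By (11), these hold with margin $\gtrsim n_s^{-3}$. Since $\eta=\varepsilon n_s^{-3}$, condition (B) holds once $\varepsilon$ is a sufficiently small absolute constant. We fix such an $\varepsilon$. The rescaled network then has non-negative curvature.

### Growth and displacement

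We have $|S(o,s)|\asymp n_s\asymp F_s\asymp\sum_km(s,k)$. Hence
$$\log F_s-\log F_{s-1}\asymp\beta_s .$$
Let $T_j$ be the first $s$ with $n_s=N_j$. For $T_{j-1}<s\le T_j$ we have $\beta_s=\varepsilon N_j^{-4}$, and over this interval $\log F_s$ increases by $\frac12\log N_j+O(1)$. So, for large $j$,
$$T_j\asymp N_j^4\log N_j,\qquad T_{j-1}=o(T_j).$$

Put $R_j=\lfloor T_j/2\rfloor$. Since $F_s$ is increasing, there is a constant $\gamma'>0$ such that
$$\frac{|B(o,2R_j)|}{|B(o,R_j)|}\gtrsim\frac{F_{\lfloor3R_j/2\rfloor}}{F_{R_j}}\ge N_j^{\gamma'} .$$
As $R_j\le N_j^5$ for large $j$, this proves the first assertion of Theorem 4.

The level $s(X_t)=d(o,X_t)$ is a submartingale. Until the hitting time $\tau$ of level $T_j$, its drift is at least some $b_j\asymp N_j^{-4}$. With $t_j=\lceil T_j/b_j\rceil$,
$$\mathbb E_o\,s(X_{t_j})\ge\mathbb E_o\,s(X_{t_j\wedge\tau})\ge\max\big\{T_j\,\mathbb P(\tau\le t_j),\ b_jt_j\,\mathbb P(\tau>t_j)\big\}\ge\frac{T_j}2 .$$
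Finally, $T_j^2/t_j\asymp b_jT_j\asymp\log N_j\asymp\log t_j$. This proves the second assertion. ∎
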